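\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathbf F}
\newcommand{\En}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Minimizing properties of Plateau partitions via local calibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A Plateau partition of an open subset of $\R^n$ is a stationary partition whose singularities are triple junctions, tetrahedral junctions, or their higher simplicial analogues. Its interfaces may be curved, and their curvature need not be bounded. In every dimension and for any number of phases we show that such a partition: \emph{i)} is an $L^1$-local minimizer if it is flat, \emph{ii)} is calibrated, and uniquely minimizing, near each of its points, \emph{iii)} is an $L^1$-local minimizer, with a sharp quadratic estimate, if it is strictly stable. In $\R^3$ the second result gives the converse of Taylor's theorem: a set obeying Plateau's laws is locally area minimizing. The main tool is an explicit family of vector fields which absorbs the errors of an approximate calibration at all singular strata at once.
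\end{abstract}

\textbf{Mathematics Subject Classification (2020)}: 49Q20, 49Q05, 53C38, 53A10.

\section{Introduction}

The minimal partition problem asks to divide an open set of $\R^n$ into phases $F_1,\dots,F_N$, with prescribed boundary values and possibly prescribed volumes, so as to minimize
\[
\sum_{i<j}\sigma_{ij}\,\Ha^{n-1}(\partial^*F_i\cap\partial^*F_j),
\]
where the $\sigma_{ij}>0$ are given surface tensions. For equal tensions and no volume constraint, the interfaces of a planar minimizer form a minimal network: they are segments meeting in threes at $120$ degrees. In $\R^3$, by Taylor's theorem \cite{Ta}, they obey Plateau's laws: they are minimal surfaces meeting in threes at $120$ degrees along curves, which meet in fours at tetrahedral points. We are interested in the extent to which these necessary conditions are sufficient.

The natural tool is the paired calibration of Lawlor and Morgan \cite{LM1}, a family of divergence free fields $\Phi_i$ such that $|\Phi_i-\Phi_j|\le\sigma_{ij}$ everywhere and $\Phi_i-\Phi_j$ is $\sigma_{ij}$ times the unit normal on the interface between the phases $i$ and $j$. Constant fields calibrate the cone over the skeleton of a regular simplex. Pluda and Pozzetta \cite[Theorem 1.2]{PP} calibrated the three-phase partition induced by a planar minimal network in a thin neighborhood of the network. Fischer, Hensel, Laux and Simon \cite[Theorem 1]{FHLS} proved that flat planar partitions with triple junctions are minimizing in an $L^1$-neighborhood, for any number of phases, provided that
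\begin{equation}\label{eq:simplex}
\text{the numbers $\sigma_{ij}$ are the edge lengths of a nondegenerate simplex in $\R^{N-1}$.}
\end{equation}
As for curved interfaces, Lawlor and Morgan \cite{LM2} proved by slicing that small pieces of a triple junction of minimal hypersurfaces minimize area. We know of no corresponding result at a curved tetrahedral point, where the interfaces are only known to be $C^{1,\alpha}$.

In this paper we remove the restrictions to the plane, to flat interfaces and to triple junctions. We work with \emph{Plateau partitions}, see Definition \ref{def:plateau}. Under \eqref{eq:simplex}, and in particular for equal tensions, these are just the stationary partitions that are locally $C^{1,\alpha}$-diffeomorphic to a simplicial cone times a Euclidean space. Below, $\En$ is the interface energy, with optional pressure terms.

\begin{teo}[cf. Theorem \ref{thm:flat}]\label{thm:1}
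Let $\E$ be a Plateau partition of $U\subset\R^n$ with flat interfaces and no pressures, and let $K\subset U$ be compact. Then $\En(\F)\ge\En(\E)$ for every partition $\F$ that agrees with $\E$ outside $K$ and is close enough to $\E$ in $L^1$.
\end{teo}

The case $n=2$ contains the minimality statements of \cite[Theorem 1.2]{PP} and \cite[Theorem 1]{FHLS}, see Remark \ref{rem:planar}. Our main results concern curved partitions.

\begin{teo}[cf. Theorem \ref{thm:local} and Corollary \ref{cor:taylor}]\label{thm:2}
Let $\E$ be a Plateau partition of $U\subset\R^n$. Every point of $U$ is the center of a ball in which $\E$ has a one-sided paired calibration and is the unique minimizer of $\En$ under compactly supported changes.

In particular, a reduced closed set in $\R^3$ is locally area minimizing in the sense of Almgren if and only if it obeys Plateau's laws.
\end{teo}

\begin{teo}[cf. Theorem \ref{thm:stable}]\label{thm:3}
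Let $\E$ be a Plateau partition of $U\subset\R^n$ whose second variation is positive on nonzero variations supported in a compact set $K\subset U$. Then there is $c>0$ such that
\[
\En(\F)-\En(\E)\ge c\,|\F\triangle\E|^2
\]
for every partition $\F$ that agrees with $\E$ outside $K$ and is close enough to $\E$ in $L^1$. The same holds under volume constraints.
\end{teo}

Competitors may have any topology and may contain phases that do not occur in $\E$. A version for bubble clusters, modulo rigid motions, is given in Corollary \ref{cor:cluster}. For smooth hypersurfaces, results like Theorem \ref{thm:3} are due to White \cite{Wh}, Morgan and Ros \cite{MR}, Acerbi, Fusco and Morini \cite{AFM}, and De Philippis and Maggi \cite{DM}. With triple junctions, quadratic stability is known for standard double bubbles \cite{CLM,Zh}, where it is proved through the regularity of almost minimizers. Here no regularity theory is applied to competitors, and this is what allows us to reach all simplicial singularities.

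Several ingredients are borrowed. ``One-sided'' means that the divergence condition is an inequality, as for the sub-calibrations of \cite{DP} and in the convex relaxation of \cite{CCP}. The idea of gluing local fields and absorbing the errors in the tilt excess comes from \cite{FHLS}. Our extension of the normals across a triple junction is a static counterpart of a construction of Hensel and Laux \cite{HL} for mean curvature flow in $\R^3$, in which tetrahedral points were left open. The curvature bound near tetrahedral points is due to Milman and Neeman \cite{MN}. The main new ingredient is the correction \eqref{eq:phi}, a calibration form of Hardy's inequality.

\medskip
\textbf{Organization.} Terminology is fixed in Section \ref{sec:def}. Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} are proved in Sections \ref{sec:flat}, \ref{sec:local} and \ref{sec:stable}, respectively. Their sharpness and limits are discussed in Remark \ref{rem:sharp}.

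\subsection{Plateau partitions}\label{sec:def}

Fix $n,N\ge2$, $\alpha\in(0,1)$, an open set $U\subset\R^n$, tensions $\sigma_{ij}=\sigma_{ji}>0$ for $i\ne j$, and pressures $\lambda_i\in\R$. We refer to \cite{AFP} for Caccioppoli partitions. For such a partition $\F=(F_1,\dots,F_N)$ of $U$, let $\Sigma^\F_{ij}=\partial^*F_i\cap\partial^*F_j$, let $\nu^\F_{ij}$ be the unit normal from $F_i$ into $F_j$, and set
\[
P_\F=\sum_{i<j}\sigma_{ij}\,\Ha^{n-1}|_{\Sigma^\F_{ij}},\qquad
\En(\F,\Omega)=P_\F(\Omega)-\sum_i\lambda_i|F_i\cap\Omega| .
\]
Given a partition $\E$ and a compact set $K\subset U$, let $\A(K)$ be the class of partitions equal to $\E$ a.e. outside $K$. For $\F\in\A(K)$, the difference $\En(\F)-\En(\E)$ is computed in any open $\Omega$ with $K\subset\Omega\Subset U$, and $|\F\triangle\E|=\sum_i|F_i\triangle E_i|$. Integrals are taken with respect to the Hausdorff measure of the appropriate dimension.

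Let now $E_1,\dots,E_N$ be disjoint open subsets of $U$, possibly empty, whose closures cover $U$. For $x\in U$ put $I(x)=\{i:x\in\overline{E_i}\}$, and define the \emph{faces}, the \emph{triple junction set} and the \emph{higher singular set} by
\[
\Sigma_{ij}=\{x:I(x)=\{i,j\}\},\qquad\Gamma=\{x:|I(x)|=3\},\qquad S=\{x:|I(x)|\ge4\}.
\]
We write $\nu_{ij}$ for the normal from $E_i$ into $E_j$, $A=D\nu_{ij}$ for the shape operator, and $\mu_{ij}$ for the outer unit conormal of $\Sigma_{ij}$ along $\Gamma$.

\begin{defn}\label{def:plateau}
$\E=(E_1,\dots,E_N)$ is a \emph{Plateau partition} if the following hold.
\begin{itemize}
\item[(P1)] Near each $x_0\in U$ there are $C^{1,\alpha}$ functions $u_a$, $a\in I(x_0)$, with affinely independent gradients, such that $E_a=\{u_a<u_b\text{ for all }b\in I(x_0)\setminus\{a\}\}$. The faces are smooth up to $\Gamma$.
\item[(P2)] $\sigma_{ij}\dv_{\Sigma_{ij}}\nu_{ij}=\lambda_i-\lambda_j$ on $\Sigma_{ij}$.
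\item[(P3)] For each $x\in U$ there are $p_1,\dots,p_N\in\R^n$ such that, for $i\neq j$, we have $p_i-p_j=\sigma_{ij}\nu_{ij}(x)$ if $i,j\in I(x)$, and $|p_i-p_j|<\sigma_{ij}$ otherwise.
\end{itemize}
\end{defn}

\begin{rem}\label{rem:P3}
Condition (P3) contains the force balance
\begin{equation}\label{eq:herring}
\sigma_{ij}\nu_{ij}+\sigma_{jk}\nu_{jk}+\sigma_{ki}\nu_{ki}=0\qquad\text{where }I(x)=\{i,j,k\}.
\end{equation}
Under \eqref{eq:simplex} it says no more. Indeed, \eqref{eq:herring} extends by continuity to every triple in $I(x)$, and this yields the $p_i$ with $i\in I(x)$. They span a simplex congruent to a face of the simplex in \eqref{eq:simplex}, and the other $p_b$ are obtained by projecting the remaining vertices orthogonally onto the affine hull of that face. Also, smoothness up to $\Gamma$ follows from the other conditions by \cite[Section 5]{KNS}.
\end{rem}

From now on $\E$ is a Plateau partition. We use the distances
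\[
\delta_i=\min\{1,\dist(\cdot,E_i)\},\qquad r=\min\{1,\dist(\cdot,\Gamma\cup S)\},\qquad\varrho=\min\{1,\dist(\cdot,S)\}.
\]
The symbols $\lesssim$ and $\approx$ hide positive constants that depend on $\E$ and on the compact region considered. Near a point $x_0$, with $I=I(x_0)$, we put
\[
s_a=u_a-\min_{b\in I}u_b\quad(a\in I),\qquad d_J=\sum_{a\in J}s_a\quad(J\subset I).
\]
For $j\in I$, the functions $u_a-u_j$, $a\ne j$, are part of a $C^{1,\alpha}$ coordinate system. In these coordinates $E_j$ is an orthant times a Euclidean space, with facets $\overline{\Sigma_{aj}}$. Hence $d_J\approx\dist(\cdot,\bigcap_{a\in J}\overline{E_a})$ near $x_0$, and for $i,j\in I$
\begin{equation}\label{eq:dist}
\delta_i\approx s_i,\qquad\dist(\cdot,\Sigma_{ij})\approx s_i+s_j,\qquad r\approx\min_{|J|=3}d_J,\qquad\varrho\approx\min_{|J|=4}d_J ,
\end{equation}
where an empty minimum equals $1$. For $b\notin I$ we have $\delta_b\approx1$.

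\section{Local minimality of flat partitions}\label{sec:flat}

Given fields $\Phi_1,\dots,\Phi_N$ we always write
\[
\xi_{ij}=\Phi_i-\Phi_j,\qquad D_{ij}=\dv\xi_{ij}-\lambda_i+\lambda_j .
\]

\begin{defn}\label{def:cal}
A \emph{one-sided paired calibration} for $\E$ is a family of continuous $W^{1,1}_{\rm loc}$ fields $\Phi_1,\dots,\Phi_N$ such that, for $i\ne j$,
\[
1)\ \ \xi_{ij}=\sigma_{ij}\nu_{ij}\text{ on }\Sigma_{ij},\qquad
2)\ \ |\xi_{ij}|\le\sigma_{ij},\qquad
3)\ \ D_{ij}\ge0\text{ a.e. in }E_j .
\]
\end{defn}

The next identity shows that such a calibration implies minimality.

\begin{lemma}\label{lem:identity}
Let $\Phi_a$ be continuous $W^{1,1}_{\rm loc}$ fields satisfying $1)$ in a neighborhood of $K$. For $\F\in\A(K)$ and $\eta$ of class $C^1$, set
\[
R(\F,\eta)=\sum_{i<j}\int_{\Sigma^\F_{ij}}\eta\,(\sigma_{ij}-\xi_{ij}\cdot\nu^\F_{ij})+\sum_{i\ne j}\int_{F_i\cap E_j}\eta\,D_{ij}.
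\]
Then
\begin{equation}\label{eq:identity}
R(\F,\eta)=\int\eta\,d(P_\F-P_\E)-\sum_a\int(\chi_{F_a}-\chi_{E_a})(\lambda_a\eta+\Phi_a\cdot\nabla\eta).
\end{equation}
In particular $\En(\F)-\En(\E)=R(\F,1)$.
\end{lemma}

\begin{proof}
By mollification, the divergence theorem applies to continuous $W^{1,1}_{\rm loc}$ fields. With $1)$ it gives
\[
\sum_a\int(\chi_{F_a}-\chi_{E_a})\dv(\eta\Phi_a)=\sum_{i<j}\int_{\Sigma^\F_{ij}}\eta\,\xi_{ij}\cdot\nu^\F_{ij}-\int\eta\,dP_\E .
\]
It remains to note that $\sum_a(\chi_{F_a}-\chi_{E_a})(\dv\Phi_a-\lambda_a)$ equals $D_{ij}$ on $F_i\cap E_j$ if $i\ne j$, and vanishes on $F_i\cap E_i$.
\end{proof}

\begin{teo}\label{thm:flat}
Let $\E$ be a Plateau partition with $A=0$ on all faces and $\lambda_1=\dots=\lambda_N=0$. For every compact $K\subset U$ there is $\eps>0$ such that $\En(\F)\ge\En(\E)$ for all $\F\in\A(K)$ with $|\F\triangle\E|\le\eps$.
\end{teo}

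\begin{proof}
Cover $K$ by finitely many coordinate boxes $B_l$ as in (P1), centered at points $x_l$ and meeting only the phases in $I(x_l)$. In $B_l$ each face is connected, so its normal is constant. Let $p^l_a$ be given by (P3) at $x_l$, let $\eta_l\in C_c^\infty(B_l)$ be a partition of unity near $K$, and put $\Phi_a=\sum_l\eta_lp_a^l$. Then $1)$ and $2)$ hold.

If $c_0\in(0,1)$ is small and $x\in K\cap E_j$ satisfies $\delta_i(x)\le c_0$, then by \eqref{eq:dist} some $y\in\Sigma_{ij}$ lies in every $B_l$ such that $x\in\operatorname{supp}\eta_l$. For these $l$ we have $p_i^l-p^l_j=\sigma_{ij}\nu_{ij}(y)$, so $\dv\xi_{ij}(x)=0$. Thus Lemma \ref{lem:identity} gives
\begin{equation}\label{eq:flat}
\En(\F)-\En(\E)\ge T-C\sum_im_i(c_0),
\end{equation}
where $T=\sum_{i<j}\int_{\Sigma_{ij}^\F}(\sigma_{ij}-\xi_{ij}\cdot\nu^\F_{ij})\ge0$ and $m_i(t)=|F_i\cap\{\delta_i>t\}|\le\eps$.

Fix $i$. If $i\in I(x_l)$, affine independence provides $v^l\in\R^n$ with $v^l\cdot\nu_{ij}(x_l)=2$ for all $j\in I(x_l)\setminus\{i\}$. Otherwise let $v^l=0$. For all $j\ne i$ and all unit vectors $\nu$,
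\[
v^l\cdot\nu\ge1-C\big(\sigma_{ij}-(p^l_i-p^l_j)\cdot\nu\big).
\]
Indeed, the bracket equals $\frac12\sigma_{ij}|\nu-\nu_{ij}(x_l)|^2$ if $i,j\in I(x_l)$, and otherwise it has a positive lower bound. Hence $v=\sum_l\eta_lv^l$ satisfies $v\cdot\nu\ge1-C(\sigma_{ij}-\xi_{ij}\cdot\nu)$. Integrate this over $\partial^*F_i\cap\{\delta_i>t\}$, and apply the divergence theorem to $v$ on $F_i\cap\{\delta_i>t\}$. By the coarea formula, the perimeter of the latter set is at most $C(T+m_i(t)-m_i'(t))$ for a.e. $t\in(0,c_0)$. For small $\eps$, the isoperimetric inequality then gives
\[
m_i(t)^{1-1/n}\le C_1\big(T-m_i'(t)\big)\qquad\text{for a.e. }t\in(0,c_0).
\]
We conclude as in the classical density estimates. If $m_i^{1-1/n}>2C_1T$ on all of $(0,c_0)$, then $(m_i^{1/n})'\le-1/(2nC_1)$ a.e., which is impossible for small $\eps$. Therefore $m_i(c_0)\le2C_1\eps^{1/n}T$, and the claim follows from \eqref{eq:flat}.
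\end{proof}

\begin{rem}\label{rem:planar}
A flat partition of a planar domain $D$ as in \cite{FHLS} becomes a Plateau partition of a neighborhood of $K=\overline D$ once its outer edges are slightly prolonged. A competitor with the same trace on $\partial D$, extended by $\E$, lies in $\A(K)$ and has the same energy difference. The same applies to the tubular neighborhoods of \cite{PP}, where closeness in $L^1$ is automatic if the tube is thin.
\end{rem}

\section{Minimality in small balls}\label{sec:local}

We begin with the geometry of a triple junction. Near a point of $\Gamma$, number the three faces in cyclic order by $k=1,2,3$, so that \eqref{eq:herring} reads $\sum_k\sigma_k\nu_k=0$. One and the same quarter turn of the normal plane of $\Gamma$ takes each $\nu_k$ to $\mu_k$, so $\sum_k\sigma_k\mu_k=0$. The mean curvature of the $k$-th face is $\mu_k\cdot A_k\mu_k+\dv_\Gamma\nu_k$. Thus (P2) and \eqref{eq:herring} give $\sum_k\sigma_k\,\mu_k\cdot A_k\mu_k=0$, and there is a unique vector $\omega$ normal to $\Gamma$ such that
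\[
\omega\cdot\mu_k=\mu_k\cdot A_k\mu_k\quad(k=1,2,3).\qquad\text{We set }q_k=\omega\cdot\nu_k .
\]
Reversing the cyclic order changes the sign of both $\omega$ and $\nu_k$. So we have defined a function $q_{ij}=q_{ji}$ on $\Gamma\cap\overline{\Sigma_{ij}}$.

The next lemma provides an approximate calibration.

\begin{lemma}\label{lem:tame}
Let $x_0\in U$, $I=I(x_0)$, and let $p_a$ be given by {\rm(P3)} at $x_0$. Near $x_0$ there are functions $u_a$ as in {\rm(P1)} and $C^{0,\alpha}$ fields $\Phi^0_a$, $a\in I$, all of class $C^2$ outside $S$, such that:
\begin{itemize}
\item[(a)] $\nabla u_a(x_0)=\Phi_a^0(x_0)=p_a$, \ $|\nabla^2u_a|+|\nabla\Phi^0_a|\lesssim\varrho^{\alpha-1}$, \ and $|\nabla^2\Phi_a^0|\lesssim\varrho^{\alpha-2}$;
\item[(b)] on $\Sigma_{ij}$ we have $\xi^0_{ij}=\sigma_{ij}\nu_{ij}$ and $\nu_{ij}\cdot\partial_{\nu_{ij}}\xi_{ij}^0=0$, and on $\Gamma\cap\overline{\Sigma_{ij}}$ we have $\mu_{ij}\cdot\partial_{\nu_{ij}}\xi^0_{ij}=\sigma_{ij}q_{ij}$.
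\end{itemize}
In particular $|A|+|q_{ij}|\lesssim\varrho^{\alpha-1}$.
\end{lemma}

\begin{proof}
We may assume $|I|\ge2$. Let $\tilde u_a$ be given by (P1), and put $m=\sigma_{ij}/|\nabla(\tilde u_i-\tilde u_j)|$ on $\overline{\Sigma_{ij}}$. By (P3) and affine independence, these definitions agree where faces meet. The estimate for $d_J$ preceding \eqref{eq:dist} shows that two points $x,x'$ on different faces are within $C|x-x'|$ of the intersection of the two closed faces. So $m$ is $C^{0,\alpha}$ on the union of the faces, and we extend it as a $C^{0,\alpha}$ function. The fields $\tilde\Phi_a=m\nabla\tilde u_a$ satisfy $\tilde\xi_{ij}=\sigma_{ij}\nu_{ij}$ on $\overline{\Sigma_{ij}}$. Multiplying the $\tilde u_a$ by a constant and adding a common linear function, we arrange $m(x_0)=1$ and $\nabla\tilde u_a(x_0)=p_a$.

In Steps 1 and 2, $y$ is a point near $x_0$ with $|I(y)|\le3$, and $B_R(y)$ is a small ball meeting only the phases in $I(y)$. We rescale it to the unit ball, rescale the $\tilde u_a$ so as to preserve their gradients, and put $\vartheta=R^\alpha$. The $\tilde u_a$ are then $O(\vartheta)$-close in $C^{1,\alpha}$ to their first order Taylor polynomials at $y$, and the mean curvatures are constants of size $O(\vartheta)$. We shrink the ball by a fixed factor finitely many times.

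\emph{Step 1. For each fixed $\ell$, the faces are contained in graphs, over their tangent planes at $y$, of $C^\ell$ norm $O(\vartheta)$.} For $|I(y)|=2$ this is the interior Schauder estimate. Let $|I(y)|=3$. Write $\R^n=\R^{n-2}\times\R^2$, where $\R^{n-2}=T_y\Gamma$, and put $\nu_k^0=\nu_k(y)$ and $e_k=-\mu_k(y)$. Then $\Gamma$ is the graph of an $\R^2$-valued map $\gamma$, and the $k$-th face is
\[
\{x'+\tau e_k+w_k(x',\tau)\nu_k^0:\ \tau>\gamma(x')\cdot e_k\}.
\]
Here $\gamma$ and $w_k$ are defined on full balls by the implicit function theorem, and are $O(\vartheta)$ in $C^{1,\alpha}$.

We fix the free boundary by a tangential shift, in the spirit of \cite{DGK}. Choose a linear map $L:\R^3\to\R^2$ such that $L(W)\cdot\nu^0_k=W_k$ whenever $\sum_k\sigma_kW_k=0$. By contraction, solve
\[
W_k(x',\tau)=w_k\big(x',\tau+L(W(x',\tau))\cdot e_k\big),\qquad k=1,2,3.
\]
Then $\|W\|_{C^{1,\alpha}}=O(\vartheta)$, and $W_k(x',0)=\gamma(x')\cdot\nu^0_k$ by uniqueness. So $x'+(\tau+L(W)\cdot e_k)e_k+W_k\nu_k^0$, with $\tau\ge0$, parametrizes the closed $k$-th face, and $W$ is smooth on $\{\tau\ge0\}$. The normal is $\nu_k^0-\partial_\tau W_k\,e_k-\nabla_{x'}W_k+O(|DW|^2)$, and $\sum_k\sigma_ke_k=0$ is the only linear relation among the $e_k$. Hence (P2) and \eqref{eq:herring} give
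\begin{gather*}
\Delta W_k=a_k(DW)\cdot D^2W+c_k\qquad\text{for }\tau>0,\\
\sum_k\sigma_kW_k=0,\qquad\partial_\tau(W_k-W_l)=b_{kl}(DW)\qquad\text{for }\tau=0.
\end{gather*}
The $c_k=O(\vartheta)$ are constants, the functions $a_k,b_{kl}$ are smooth, $a_k(0)=0$, and $b_{kl}$ vanishes to second order at $0$. This is a Dirichlet problem for $\sum_k\sigma_kW_k$ and a Neumann problem for each $W_k-W_l$. Suppose that $\ell\ge2$ and $\|W\|_{C^{\ell-1,\alpha}}=O(\vartheta)$. The scalar Schauder estimates \cite[Chapter 6]{GT} and interpolation give, on half balls of radii $s<s'$,
\[
\|W\|_{C^{\ell,\alpha}(B_s^+)}\le\big(C\vartheta+\tfrac14\big)\|W\|_{C^{\ell,\alpha}(B_{s'}^+)}+C(s'-s)^{-C}\vartheta .
\]
For small $\vartheta$, the usual iteration on the radii absorbs the first term. By induction, $W$ is $O(\vartheta)$ in $C^{\ell,\alpha}$. So are $\gamma$ and the restrictions of the $w_k$ to the faces, and we extend these restrictions with the same bound.

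\emph{Step 2. Construction in one ball.} Here $O(\vartheta)$ refers to a $C^\ell$ norm with $\ell$ fixed and large; only boundedly many derivatives are lost. Let $|I(y)|=3$, and let $t_k$ be the signed distance from the extended $k$-th face, with $\nabla t_k=\nu_k$ on the face. The function $\sum_k\sigma_kt_k$ is $O(\vartheta)$ and vanishes on $\Gamma$ together with its gradient. By Taylor's formula in the coordinates $(x',t_1,t_2)$, it equals $b_1\sigma_1t_1+b_2\sigma_2t_2$, where the $b_k$ are $O(\vartheta)$ and vanish on $\Gamma$. With $b_3=0$, the functions $\hat t_k=(1-b_k)\sigma_kt_k$ have sum zero.

Choose fields $X_k=O(\vartheta)$, orthogonal to $\nabla t_k$, with $X_k=q_k\mu_k$ on $\Gamma$. The field $e=\sum_k\sigma_k(\nabla t_k+t_kX_k)$ is $O(\vartheta)$ and vanishes on $\Gamma$. We claim that $De$ vanishes on $\Gamma$ too. The frames $(\nu_k,\mu_k)$ differ by constant rotations along $\Gamma$, so the component of $A_k\mu_k$ tangent to $\Gamma$ is a vector $\kappa$ independent of $k$. For $z$ normal to $\Gamma$ we get
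\[
\partial_ze=\sum_k\sigma_k\Big[(z\cdot\mu_k)\big((\omega\cdot\mu_k)\mu_k+\kappa\big)+(z\cdot\nu_k)(\omega\cdot\nu_k)\mu_k\Big]
=\sum_k\sigma_k\big[(z\cdot\omega)\mu_k+(z\cdot\mu_k)\kappa\big]=0 .
\]
Since $2\hat t_1\hat t_2=\hat t_3^2-\hat t_1^2-\hat t_2^2$, Taylor's formula gives $e=\sum_k\hat t_k^2Z_k$ with $Z_k=O(\vartheta)$. The three fields
\[
\xi_k=\sigma_k(\nabla t_k+t_kX_k)-\hat t_k^2Z_k
\]
have sum zero and satisfy (b). If $|I(y)|=2$, we simply take $\hat t=\sigma t$ and $\xi=\sigma\nabla t$.

Now choose $u_a^y$ and $\Phi_a^y$ as follows. For one index in $I(y)$, and for all $a\in I\setminus I(y)$, take the Taylor polynomial of $\tilde u_a$ at $y$ and the constant $\tilde\Phi_a(y)$. Determine the others by requiring that the differences across the $k$-th face be $\hat t_k/m(y)$ and $\xi_k$. In the original scale, on a ball $B_{\theta R}(y)$ with $\theta>0$ fixed, (b) holds, $u_i^y=u_j^y$ on $\Sigma_{ij}$, and
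\begin{equation}\label{eq:ball}
R^{-1}|u_a^y-\tilde u_a|+|\nabla u^y_a-\nabla\tilde u_a|+R|\nabla^2u^y_a|+|\Phi^y_a-\tilde\Phi_a|+R|\nabla\Phi^y_a|+R^2|\nabla^2\Phi^y_a|\lesssim R^\alpha .
\end{equation}

\emph{Step 3. Gluing.} If $|I|\le3$, use a single ball with $y=x_0$. Let $|I|\ge4$ and let $x\notin S$ be near $x_0$. Order the values $s_a(x)$, computed from $\tilde u$, as $0=s^1\le s^2\le\dots$, so that $s^4\approx\varrho(x)$. Given $M>1$, let $k\le3$ be the largest index with $s^k\le s^{k+1}/M$. Then $s^{k+1}\ge M^{-2}s^4$. Lowering the $k$ smallest values to $0$, we get a point $y$ with $|I(y)|=k$ and $|x-y|\lesssim s^{k+1}/M$. The ball of radius $R=cs^{k+1}$ about $y$ meets only the phases in $I(y)$, with $c$ independent of $M$. For a fixed large $M$ we conclude that $R\approx\varrho(x)$ and $x\in B_{\theta R/2}(y)$.

We can therefore average the $u^y_a$ and $\Phi^y_a$ by a Whitney partition of unity on the complement of $S$, whose derivatives of order $l$ are $O(\varrho^{-l})$. Call the results $u_a$ and $\Phi_a^0$, and extend them to $S$ by $\tilde u_a$ and $\tilde\Phi_a$. From \eqref{eq:ball} we obtain (a) and
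\[
\varrho^{-1}|u_a-\tilde u_a|+|\nabla u_a-\nabla\tilde u_a|+|\Phi_a^0-\tilde\Phi_a|\lesssim\varrho^\alpha ,
\]
so $u_a\in C^{1,\alpha}$ and $\Phi^0_a\in C^{0,\alpha}$. All the local fields $\xi^y_{ij}$ agree on $\Sigma_{ij}$. Hence the derivatives of the partition of unity cancel there, and (b) is preserved.

Finally, in all cases $u_i-u_j$ vanishes on the facet $\overline{\Sigma_{ij}}$ of $E_j$, and has the same gradient at $x_0$ as $\tilde u_i-\tilde u_j$. Integrating along coordinate lines, we see that it is positive in $E_j$ near $x_0$. So the $u_a$ define the same partition.
\end{proof}

Put $\beta=\alpha/2$ and introduce the following weights, all understood to vanish where $\delta_i=0$:
\[
\psi_i=\min\{1,\delta_i/\varrho\},\qquad h_i=\delta_i(\delta_i+\varrho)^{\beta/2-1},\qquad G_i=\delta_i(\delta_i+r)^{-1/2}+\varrho^{\beta-1}\psi_i .
\]
Note that $h_i$ is bounded and $h_i,G_i\ge\delta_i/2$.

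\begin{teo}\label{thm:local}
Let $\E$ be a Plateau partition. Every $x_0\in U$ is the center of a ball $B$ on which there are continuous fields $\Phi_1,\dots,\Phi_N$, locally Lipschitz outside $S$, such that for some $c>0$ and all $i\ne j$:
\begin{itemize}
\item[\rm(K1)] $\xi_{ij}=\sigma_{ij}\nu_{ij}$ on $\Sigma_{ij}$, and $|\nabla\Phi_i|\lesssim\varrho^{\beta-1}$;
\item[\rm(K2)] $|\xi_{ij}|\le\sigma_{ij}-c(h_i^2+h_j^2)$;
\item[\rm(K3)] $D_{ij}\ge c\,G_i$ a.e. in $E_j$;
\item[\rm(K4)] $\xi_{ij}(y+t\nu_{ij}(y))=\sigma_{ij}(\nu_{ij}(y)+tX_{ij}(y))+o(t)$ locally uniformly in $y\in\Sigma_{ij}$, where $X_{ij}$ is continuous up to $\Gamma$ and $X_{ij}\cdot\mu_{ij}=q_{ij}$ on $\Gamma$.
\end{itemize}
In particular $\E$ has a one-sided paired calibration in $B$, and $\En(\F)>\En(\E)$ whenever $\F$ equals $\E$ outside a compact subset of $B$ and $|\F\triangle\E|>0$.
\end{teo}

\begin{proof}
Since $\Ha^{n-1}(S)=0$ and $\varrho^{\beta-1}$ is integrable, (K1) implies $\Phi_i\in W^{1,1}$. So the last assertion follows from Lemma \ref{lem:identity}.

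Take $u_a$ and $\Phi^0_a$ from Lemma \ref{lem:tame}. We write $o(1)$ for quantities that tend to $0$ uniformly with the radius of $B$. For $a\in I$, let $v_a(x)$ be the unique vector in the span of the $\xi^0_{ij}(x)$ such that
\begin{equation}\label{eq:dual}
v_a\cdot\xi^0_{ij}=\one_{\{a=i\}}-\one_{\{a=j\}}\qquad(i,j\in I).
\end{equation}
Then $v_a\in C^{0,\alpha}$ and $|\nabla v_a|\lesssim\varrho^{\alpha-1}$. In $E_j$ we have $s_i=u_i-u_j$, and for $a,i\in I\setminus\{j\}$
\begin{equation}\label{eq:vs}
v_a\cdot\nabla s_i=\one_{\{a=i\}}+o(1),\qquad\quad|v_a\cdot\nabla s_i|\lesssim\varrho^{\alpha-1}s_i\quad\text{if }a\ne i .
\end{equation}
Moreover, for $i,j\in I$ and $d=\dist(\cdot,\Sigma_{ij})$,
\begin{equation}\label{eq:err}
\big||\xi^0_{ij}|^2-\sigma_{ij}^2\big|\lesssim d^2(d+\varrho)^{\alpha-2}\ \text{ in }B,\qquad\quad|D^0_{ij}|\lesssim\varrho^{\alpha-1}\psi_i\ \text{ in }E_j .
\end{equation}
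To see the last three bounds, note that by Lemma \ref{lem:tame}(b), (P2) and \eqref{eq:dual}, the following vanish on $\Sigma_{ij}$: the function $v_a\cdot\nabla(u_i-u_j)$ for $a\notin\{i,j\}$, the function $|\xi_{ij}^0|^2-\sigma_{ij}^2$ and its gradient, and $D^0_{ij}$. Where $d\le\varrho/2$, apply Taylor's formula from a nearest point of $\overline{\Sigma_{ij}}$. Elsewhere, use H\"older continuity and $|\nabla\Phi^0_a|\lesssim\varrho^{\alpha-1}$.

We look for the calibration in the form
\[
\Phi_i=\Phi_i^0+\varphi_i\quad(i\in I),\qquad\Phi_b=p_b+\Lambda(x-x_0)+\varphi_b\quad(b\notin I),
\]
where $\varphi_i$ is continuous, $\varphi_i(x_0)=0$, and $\varphi_i=0$ in $E_i$. The constant $\Lambda$ is chosen large first, and then $B$ small. By (P3), condition (K2) holds whenever $i$ or $j$ is not in $I$.

\emph{Step 1. The correction for $|I|\ge3$.} Let $J\subset I$ have three or four elements. Put $\beta_J=3/2$ if $|J|=3$, and $\beta_J=\beta$ if $|J|=4$. In both cases $|J|+\beta_J\ge4+\beta$. Set
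\[
w_J=d_J^{\beta_J-2},\qquad Y_J=\sum_{a\in J}s_av_a,\qquad z_i^J=\min\{s_i,d_J\}\quad(i\in I),
\]
and let $z_b^J=d_J$ and $v_b=0$ for $b\notin I$. Observe that $z^J_i=s_i$ for $i\in J$. We define
\begin{equation}\label{eq:phi}
\varphi_i=\sum_J\varphi_i^J,\qquad\varphi^J_i=w_Jz_i^J\Big(Y_J-\big(\one_J(i)+\tfrac\beta4\big)z_i^Jv_i\Big),
\end{equation}
with $\varphi_i^J=0$ where $d_J=0$. Since $|Y_J|\lesssim d_J$ and $z_i^J\le d_J$, from \eqref{eq:dist} we get
\begin{equation}\label{eq:size}
|\varphi_i^J|\lesssim w_Jz_i^Jd_J\lesssim\min\{\psi_i,d_J^{\beta_J}\},\qquad|\nabla\varphi^J_i|\lesssim\varrho^{\beta-1}.
\end{equation}
This gives (K1). For the moment we drop $J$ from $w,Y,z$. For distinct $i,j\in I$, \eqref{eq:dual} gives $Y\cdot\xi^0_{ij}=\one_J(i)z_i-\one_J(j)z_j$, whence the exact identity
\begin{equation}\label{eq:slack}
\xi_{ij}^0\cdot(\varphi_i^J-\varphi_j^J)=-\tfrac\beta4\,w(z_i^2+z_j^2)-\big(\one_J(i)+\one_J(j)\big)wz_iz_j .
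\end{equation}
Next we compute $\dv\varphi_i^J$ in $E_j$, for any $i\ne j$. There $s_j=0$, so \eqref{eq:vs} gives, almost everywhere,
\begin{gather*}
\dv Y\ge|J|-1-o(1)-Cd_J\varrho^{\alpha-1},\qquad Y\cdot\nabla w=(\beta_J-2+o(1))\,w,\\
Y\cdot\nabla z_i\ge\big(\one_J(i)-o(1)-Cd_J\varrho^{\alpha-1}\big)z_i,\qquad v_i\cdot\nabla z_i\le1+o(1),\qquad z_i\,v_i\cdot\nabla w\le o(1)\,w .
\end{gather*}
The last inequality holds because $w$ is a decreasing function of $d_J$. We also have $z_i|\dv v_i|\lesssim d_J\varrho^{\alpha-1}$. Adding up and using \eqref{eq:size},
\begin{equation}\label{eq:div}
\begin{split}
\dv\varphi_i^J&\ge wz_i\Big(|J|-1+\beta_J-2+\one_J(i)-2\big(\one_J(i)+\tfrac\beta4\big)-o(1)\Big)-C\varrho^{\alpha-1}\psi_i\\
&\ge\big(\tfrac\beta2-o(1)\big)wz_i-C\varrho^{\alpha-1}\psi_i .
\end{split}
\end{equation}

\emph{Step 2. The gains exceed the errors.} Put $H_i=\sum_Jw_J(z_i^J)^2$ and $L_i=\sum_Jw_Jz_i^J$. We claim that for $i,j\in I$
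\begin{equation}\label{eq:gain}
H_i\gtrsim h_i^2,\qquad L_i\gtrsim G_i,\qquad\big||\xi_{ij}^0|^2-\sigma_{ij}^2\big|\le o(1)(H_i+H_j),\qquad\varrho^{\alpha-1}\psi_i\le o(1)L_i .
\end{equation}
If $|I|=3$, then $\varrho\approx1$, $H_i=d_I^{-1/2}s_i^2$ and $L_i=d_I^{-1/2}s_i$, so the claim follows from \eqref{eq:err}. If $|I|\ge4$, we make three choices of $J$ by means of \eqref{eq:dist}. A triple containing $i$ with $d_J\lesssim s_i+r$ gives $L_i\gtrsim\delta_i(\delta_i+r)^{-1/2}$. A quadruple containing $i$ with $d_J\lesssim s_i+\varrho$ gives $H_i\gtrsim h_i^2$. A quadruple with $d_J\approx\varrho$ gives $L_i\gtrsim\varrho^{\beta-1}\psi_i$, and this holds for $i\notin I$ as well. The claim follows from \eqref{eq:err} because $\alpha>\beta$.

By \eqref{eq:size} we also have $|\varphi_i|^2\lesssim\sum_Jd_J^{\beta_J}w_J(z_i^J)^2\le o(1)H_i$. Together with \eqref{eq:slack} and \eqref{eq:gain}, this yields
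\[
|\xi_{ij}|^2\le\sigma_{ij}^2-\big(\tfrac\beta2-o(1)\big)(H_i+H_j)\qquad(i,j\in I),
\]
and (K2) follows. Since $\varphi_j=0$ in $E_j$, the estimates \eqref{eq:err}, \eqref{eq:div} and \eqref{eq:gain} give $D_{ij}\ge(\frac\beta2-o(1))L_i$ there, which is (K3) for $i\in I$. For $b\notin I$ we have $G_b\approx\varrho^{\beta-1}$ and
\[
D_{bj}\ge n\Lambda+\tfrac\beta4L_b-C\varrho^{\alpha-1}\quad\text{in }E_j .
\]
The last term is absorbed by $L_b\gtrsim\varrho^{\beta-1}$ if $|I|\ge4$, and by $n\Lambda$ if $|I|=3$. This completes the proof of (K3).

Near a point of $\Sigma_{ij}$ all the $d_J$ are positive, and
\[
\varphi_i-\varphi_j=(u_i-u_j)\sum_Jw_JY_J+O(|u_i-u_j|^2).
\]
Let us approach a point $y$ with $I(y)=\{i,j,k\}$. For $J=I(y)$ we have $|w_JY_J|\lesssim d_J^{1/2}\to0$. For the other $J$, the field $w_JY_J$ tends to a combination of the $v_a(y)$ with $a\notin I(y)$. By \eqref{eq:dual} these vectors are tangent to $\Gamma$, hence orthogonal to $\mu_{ij}$. So (K4) follows from Lemma \ref{lem:tame}(b).

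\emph{Step 3. The case $|I|\le2$.} Now $r\approx\varrho\approx1$. For $b\notin I$ take $\varphi_b=0$; then (K3) holds for $i=b$ if $\Lambda$ is large. If $|I|=1$, no correction is needed. If $I=\{1,2\}$, put
\[
Y=x-x_0-\big((x-x_0)\cdot\xi^0_{12}\big)v_1,\qquad\varphi_i=\Lambda s_i\big(Y-\tfrac14s_iv_i\big)\quad(i=1,2).
\]
Then $Y\cdot\xi^0_{12}=0$ and $\dv Y=n-1+o(1)$. The function $Y\cdot\nabla(u_1-u_2)$ vanishes on $\Sigma_{12}$ and has gradient $o(1)$. Hence
\[
\xi^0_{12}\cdot(\varphi_1-\varphi_2)=-\tfrac\Lambda4(s_1^2+s_2^2),\qquad|\varphi_i|^2\le o(1)\Lambda^2s_i^2,\qquad\dv\varphi_i=\Lambda\big(n-\tfrac32+o(1)\big)s_i .
\]
For large $\Lambda$ these terms absorb the errors \eqref{eq:err}, giving (K2) and (K3). Conditions (K1) and (K4) are immediate.
\end{proof}

We now turn to soap films. Let $M\subset U\subset\R^3$ be relatively closed and \emph{reduced}, meaning that $\Ha^2|_M$ is locally finite and has support $M$. We call $M$ \emph{Almgren minimal} in a ball $B$ if $\Ha^2(M\cap B)\le\Ha^2(\phi(M\cap B))$ for every Lipschitz map $\phi:B\to B$ equal to the identity outside a compact subset of $B$. We say that $M$ \emph{obeys Plateau's laws} if it is locally the image of a plane, of a triple junction cone or of the tetrahedral cone under an ambient $C^{1,\alpha}$ diffeomorphism, for some $\alpha>0$, and its faces are minimal surfaces meeting at $120$ degrees.

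\begin{cor}\label{cor:taylor}
$M$ obeys Plateau's laws if and only if each of its points is the center of a ball in which $M$ is Almgren minimal.
\end{cor}

\begin{proof}
The ``if'' part is Taylor's theorem \cite{Ta}. Conversely, by Remark \ref{rem:P3}, near each of its points $M$ is the union of the closed faces of a Plateau partition $\E$ with $\sigma_{ij}=1$ and $\lambda_i=0$. Let $B$ be given by Theorem \ref{thm:local}, and let $\phi$ be as above. On $B\setminus\phi(M\cap B)$ the degrees $\deg(\phi,E_i\cap B,\cdot)$ are locally constant and have sum $1$. Near $\partial B$ they equal $\chi_{E_i}$. Let $F_i$ be the set where $i$ is the first index with positive degree. Then $B\cap\partial F_i\subset\phi(M\cap B)$, so $\F$ is a Caccioppoli partition equal to $\E$ near $\partial B$. Therefore
\[
\Ha^2(M\cap B)=P_\E(B)\le P_\F(B)\le\Ha^2(\phi(M\cap B)).\qedhere
\]
\end{proof}

\section{Local minimality of strictly stable partitions}\label{sec:stable}

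Fix a compact set $K\subset U$.

\begin{defn}
A \emph{variation supported in $K$} is a family $f$ of functions $f_{ij}=-f_{ji}\in H^1(\Sigma_{ij})$, vanishing a.e. outside $K$, whose traces satisfy $\sigma_{ij}f_{ij}+\sigma_{jk}f_{jk}+\sigma_{ki}f_{ki}=0$ where $I(x)=\{i,j,k\}$. The \emph{second variation} is
\[
Q(f)=\sum_{i<j}\sigma_{ij}\Big(\int_{\Sigma_{ij}}\big(|\nabla f_{ij}|^2-|A|^2f_{ij}^2\big)+\int_{\Gamma\cap\overline{\Sigma_{ij}}}q_{ij}f_{ij}^2\Big).
\]
\end{defn}

This is the usual index form of a cluster, compare \cite{MN}. Its terms are finite, by Lemma \ref{lem:tame} and the inequality
\begin{equation}\label{eq:hardy}
\int_{\Sigma_{ij}}\varrho^{\beta-2}f_{ij}^2+\int_{\Gamma\cap\overline{\Sigma_{ij}}}\varrho^{\beta-1}f_{ij}^2\lesssim\|f_{ij}\|_{H^1}^2 .
\end{equation}
To prove \eqref{eq:hardy}, recall that in a chart $\Sigma_{ij}$ is an orthant times a Euclidean space, and that $\varrho$ is comparable to the least sum of two orthant coordinates. By Fubini's theorem it suffices to treat a square, with $\varrho$ the distance from a corner. There H\"older's inequality applies, since $H^1$ functions and their traces lie in every $L^p$ with $p<\infty$.

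We measure the distance of $\F\in\A(K)$ from $\E$ by
\[
V(\F)=\sum_i\int_{F_i}\delta_i .
\]
Since $|F_i\setminus E_i|\le C\tau+V(\F)/\tau$ for every $\tau>0$, we have
\begin{equation}\label{eq:V}
|\F\triangle\E|^2\lesssim V(\F).
\end{equation}

\begin{lemma}\label{lem:global}
In a neighborhood of $K$ there are continuous $W^{1,1}_{\rm loc}$ fields satisfying {\rm(K1)}, {\rm(K2)}, {\rm(K4)} and
\begin{equation}\label{eq:garding}
D_{ij}\ge c\,G_i-C\delta_i\qquad\text{a.e. in }E_j .
\end{equation}
In particular there is $r_0>0$ such that $D_{ij}\ge0$ a.e. in $E_j\cap\{\delta_i+r\le r_0\}$.
\end{lemma}

\begin{proof}
Average finitely many calibrations $\Phi^l$ from Theorem \ref{thm:local} by a smooth partition of unity $\eta_l$. This preserves (K1), (K2) and (K4), and adds to the average of the $D^l_{ij}$ the term $\sum_l\nabla\eta_l\cdot\xi_{ij}^l$. The fields $\xi_{ij}^l$ are bounded, agree on $\Sigma_{ij}$, and have gradients $O(\varrho^{-1})$. Since $\sum_l\nabla\eta_l=0$, by \eqref{eq:dist} the extra term is $O(\psi_i)$ in $E_j$. Where $\varrho$ is small it is absorbed by $\varrho^{\beta-1}\psi_i$. Elsewhere it is $O(\delta_i)$.
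\end{proof}

We use these fields for the rest of the paper. They give compactness for competitors with small energy gap.

\begin{lemma}\label{lem:compact}
Consider a sequence of partitions $\F\in\A(K)$, whose index we omit, such that $0<\eps^2:=V(\F)\to0$ and $\En(\F)-\En(\E)\le\eps^2$. Then
\begin{equation}\label{eq:far}
|F_i\cap\{\delta_i>\tau\}|=o(\eps^2)\qquad\text{for every }\tau>0 .
\end{equation}
Moreover, along a subsequence, there is a variation $f$ supported in $K$ such that, for all $i\ne j$ and all continuous $\phi$,
\begin{equation}\label{eq:limits}
\frac1\eps\int_{F_i\cap E_j}\phi\to\int_{\Sigma_{ij}}(f_{ij})_+\,\phi,\qquad
\frac1{\eps^2}\int_{F_i\cap E_j}\delta_i\,\phi\to\frac12\int_{\Sigma_{ij}}(f_{ij})_+^2\,\phi .
\end{equation}
In particular $\sum_{i<j}\int_{\Sigma_{ij}}f_{ij}^2=2$.
\end{lemma}

\begin{proof}
\emph{Step 1. Bounds.} For a unit vector $\nu$ we have $2\sigma(\sigma-\xi\cdot\nu)=|\sigma\nu-\xi|^2+\sigma^2-|\xi|^2$. So Lemmas \ref{lem:identity} and \ref{lem:global} give
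\begin{equation}\label{eq:apriori}
\sum_{i<j}\int_{\Sigma_{ij}^\F}\big(|\sigma_{ij}\nu^\F_{ij}-\xi_{ij}|^2+h_i^2+h_j^2\big)+\sum_i\int_{F_i}G_i\lesssim\eps^2 .
\end{equation}
They also show that the surface part of $R(\F,1)$ is $O(\eps^2)$. As $D_{ij}$ is integrable and $|\F\triangle\E|\to0$, we get $R(\F,\eta)\to0$ for every $\eta$. By \eqref{eq:identity}, $P_\F\to P_\E$ weakly.

The function $\delta_i^2\chi_{F_i}$ vanishes outside $K$ and has total variation $O(\eps^2)$, by \eqref{eq:apriori}. Its norm in $L^{n/(n-1)}$ is then $O(\eps^2)$ by the Sobolev inequality, and \eqref{eq:far} follows.

\emph{Step 2. Limit over a face.} A \emph{column} is a set $\mathcal C=\{y+t\nu_{ij}(y):y\in W,\ |t|<b\}$, where $W\Subset\Sigma_{ij}$ is open and $b$ is small depending on $W$. We take $b$ so small that, in $\mathcal C$, the function $t$ is the smooth signed distance, $\delta_i=t_+$, $\delta_j=t_-$, $|t|\le\varrho/2$, and the other $\delta_a$ have a positive lower bound. By (K1), $|\xi_{ij}-\sigma_{ij}\nabla t|\lesssim h_i+h_j$ in $\mathcal C$. Hence \eqref{eq:apriori} gives
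\begin{equation}\label{eq:column}
\int_{\mathcal C\cap\Sigma_{ij}^\F}\big(|\nu^\F_{ij}-\nabla t|^2+t^2\big)\le C\eps^2,\qquad
\Ha^{n-1}\big(\mathcal C\cap\partial^*F_i\setminus\Sigma^\F_{ij}\big)\le C_{\mathcal C}\,\eps^2,
\end{equation}
where the first constant does not depend on $\mathcal C$.

Let $W$ be a coordinate ball, and put $\chi(y,\tau)=\chi_{F_i}(y+\eps\tau\nu_{ij}(y))$ for $|\tau|<b/\eps$. Let $a(\tau)$ be the measure of $\{y\in W:\chi(y,\tau)\ne\one_{\{\tau<0\}}\}$. By \eqref{eq:column}, the Cauchy--Schwarz inequality, the perimeter bound and $V(\F)=\eps^2$,
\[
\int(1+|\tau|)\,|D_y\chi|+\int(1+\tau^2)\,|D_\tau\chi|+\int|\tau|\,a(\tau)\,d\tau\le C_{\mathcal C},\qquad\int(D_\tau\chi)_+\le C_{\mathcal C}\,\eps^2 .
\]
So a subsequence converges in $L^1_{\rm loc}$ to a characteristic function that is nonincreasing in $\tau$. It has the form $\one_{\{\tau<f_{ij}(y)\}}$ with $f_{ij}\in L^2(W)$.

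The same bounds control the variation of $\tau^2a(\tau)$, so $a(\tau)\le C_{\mathcal C}\tau^{-2}$. For large $|\tau|$, the relative isoperimetric inequality in $W$ gives $a(\tau)\le C_{\mathcal C}\,a(\tau)^{1/(n-1)}|D_y\chi(\cdot,\tau)|(W)$, also when $n=2$. For large $M$ it follows that
\[
\int_{|\tau|>M}|\tau|\,a(\tau)\,d\tau\le C_{\mathcal C}M^{-2/(n-1)} .
\]
Hence the convergence holds in $L^1((1+|\tau|)\,dy\,d\tau)$. By \eqref{eq:far}, the phases other than $i,j$ have volume $o(\eps^2)$ in $\mathcal C$. This proves \eqref{eq:limits} for $\phi$ supported in $\mathcal C$, with $f_{ji}=-f_{ij}$. A diagonal argument defines $f_{ij}$ on all of $\Sigma_{ij}$. It vanishes outside $K$, and it lies in $L^2$ because $V(\F)=\eps^2$.

\emph{Step 3. Nothing concentrates on the singular set.} Fix a small $\rho>0$. Where $r,\delta_i\le\rho$ we have $\delta_i\le\sqrt{2\rho}\,G_i$. So \eqref{eq:apriori} and \eqref{eq:far} give
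\[
\int_{F_i\cap\{r<\rho\}}\delta_i\lesssim\sqrt\rho\,\eps^2+o(\eps^2).
\]
By \eqref{eq:dist}, $|K\cap\{0<\delta_i<\tau,\ r<\rho\}|\lesssim\tau\rho$ for small $\tau$. The choice $\tau=\eps/\sqrt\rho$ yields
\[
|(F_i\setminus E_i)\cap\{r<\rho\}|\lesssim\tau\rho+\eps^2/\tau\lesssim\sqrt\rho\,\eps .
\]
The rest of $F_i\cap E_j$ lies in a column, up to volume $o(\eps^2)$. Letting $\rho\to0$ proves \eqref{eq:limits}.

\emph{Step 4. $f_{ij}\in H^1(\Sigma_{ij})$.} Let $Z$ be a smooth tangent field with compact support in $\Sigma_{ij}$. Extend it, with compact support in a column, so that $Z\cdot\nabla t=0$. Then $\dv Z=\dv_{\Sigma_{ij}}Z$ on $\Sigma_{ij}$. If $\nu$ is the outer normal of $F_i$,
\[
\int(\chi_{F_i}-\chi_{E_i})\dv Z=\int_{\partial^*F_i}Z\cdot(\nu-\nabla t).
\]
Divide by $\eps$, and use \eqref{eq:column} and $P_\F\to P_\E$. We obtain $|\int_{\Sigma_{ij}}f_{ij}\dv Z|\le C\|Z\|_{L^2(\Sigma_{ij})}$, with $C$ independent of $Z$.

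\emph{Step 5. The junction condition.} Let $I(y)=\{1,2,3\}$, say, and let $\Phi^0_a$ be the $C^2$ fields of Lemma \ref{lem:tame} at $y$. Near $y$ choose a smooth field $\mathsf J$ of antisymmetric matrices such that $\mathsf J\nu_{ab}=\mu_{ab}$ on $\Gamma$ for $ab=12,23,31$. Put $\Theta_a=\mathsf J\Phi_a^0$ for $a\le3$, $\Theta_a=0$ otherwise, and $\Theta_{ab}=\Theta_a-\Theta_b$. For $a,b\le3$ we have $\Theta_{ab}\cdot\xi^0_{ab}=0$ and $|\xi_{ab}-\xi_{ab}^0|\lesssim\delta_a+\delta_b$. For the other pairs, $h_a+h_b\gtrsim1$. So for all pairs
\[
|\Theta_{ab}\cdot\nu_{ab}^\F|\lesssim|\sigma_{ab}\nu_{ab}^\F-\xi_{ab}|+h_a+h_b .
\]
Since $\Theta_{ab}$ is tangent to $\Sigma_{ab}$, for smooth $\zeta$ supported near $y$ the divergence theorem gives
\[
\sum_{a\ne b}\int_{F_a\cap E_b}\dv(\zeta\Theta_{ab})=\sum_{a<b}\int_{\Sigma^\F_{ab}}\zeta\,\Theta_{ab}\cdot\nu^\F_{ab}.
\]
Divide by $\eps$, and use \eqref{eq:limits}, \eqref{eq:apriori} and $P_\F\to P_\E$. This gives
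\[
\Big|\sum_{ab=12,23,31}\int_{\Sigma_{ab}}f_{ab}\dv(\zeta\Theta_{ab})\Big|\le C\|\zeta\|_{L^2(P_\E)} .
\]
Fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. Take $\zeta=\zeta_0\,(1-\theta(r/\rho))$ and let $\rho\to0$. The right-hand side tends to $0$, while the sum tends to $\int_\Gamma\zeta_0\,(\sigma_{12}f_{12}+\sigma_{23}f_{23}+\sigma_{31}f_{31})$. As $\zeta_0$ is arbitrary, $f$ is a variation.
\end{proof}

We allow a finite, possibly empty, family of constraints, given by continuous maps $g^l:U\to\R^N$. A partition $\F$, respectively a variation $f$, \emph{satisfies the constraints} if for all $l$
\[
\sum_a\int(\chi_{F_a}-\chi_{E_a})g_a^l=0,\qquad\text{respectively}\qquad\sum_{i<j}\int_{\Sigma_{ij}}f_{ij}(g_i^l-g_j^l)=0 .
\]
Constant maps give volume constraints.

\begin{teo}\label{thm:stable}
Let $\E$ be a Plateau partition and let $K\subset U$ be compact. Assume that $Q(f)>0$ for every nonzero variation $f$ supported in $K$ that satisfies the constraints. Then there are $c,c',\eps_0>0$ such that
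\[
\En(\F)-\En(\E)\ge c\,V(\F)\ge c'|\F\triangle\E|^2
\]
for every $\F\in\A(K)$ that satisfies the constraints and $|\F\triangle\E|\le\eps_0$.
\end{teo}

\begin{proof}
The second inequality is \eqref{eq:V}. If the first fails, there is a sequence as in Lemma \ref{lem:compact} that satisfies the constraints and $R(\F,1)=\En(\F)-\En(\E)\le o(\eps^2)$. Its limit $f$ is nonzero and, by \eqref{eq:limits}, satisfies the constraints. We reach a contradiction by proving $Q(f)\le0$.

\emph{Step 1. Discarding the singular set.} Let $\eta_{ij}\in C_c^\infty(\Sigma_{ij};[0,1])$ be supported where the fields are defined, and equal to $1$ near $K\cap\Sigma_{ij}\cap\{r\ge r_0/2\}$. Extend $\eta_{ij}$ constantly along normals, and multiply it by a cutoff in $t$ equal to $1$ near $t=0$. We get functions $\tilde\eta_{ij}$, $i<j$, supported in disjoint columns. Let $\tilde\eta$ be their sum. For small $\tau$ we have $\tilde\eta=1$ on $K\cap E_j\cap\{\delta_i\le\tau,\ r\ge r_0/2\}$, for all $i\neq j$. By Lemma \ref{lem:global}, on $K\cap E_j$ the function $(1-\tilde\eta)D_{ij}$ is bounded below, and it is nonnegative where $\delta_i\le\tau$. So \eqref{eq:far} and (K2) give $R(\F,1-\tilde\eta)\ge-o(\eps^2)$, and hence
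\begin{equation}\label{eq:sum}
\sum_{i<j}R(\F,\tilde\eta_{ij})\le o(\eps^2).
\end{equation}

\emph{Step 2. Lower bound on one face.} Fix $i<j$ and drop these indices. Let $Z$ be a smooth field in the column with $Z\cdot\nabla t=0$, and put
\[
Z_\eps=\frac{\nabla t+\eps Z}{\sqrt{1+\eps^2|Z|^2}} .
\]
Take $p_a$ from (P3) at some $y\in\Sigma$, and set $\pi_a=p_a\cdot\nu(y)$. Then $|\pi_a-\pi_b|\le\sigma_{ab}$ and $\pi_i-\pi_j=\sigma$. Since $|Z_\eps|=1$,
\[
\int\tilde\eta\,dP_\F\ge\sum_a\pi_a\int_{F_a}\dv(\tilde\eta Z_\eps)=\sigma\int_\Sigma\eta\,Z_\eps\cdot\nu+\sum_a\pi_a\int(\chi_{F_a}-\chi_{E_a})\dv(\tilde\eta Z_\eps).
\]
Insert this in \eqref{eq:identity}. By \eqref{eq:far}, the phases other than $i,j$ contribute $o(\eps^2)$. Thus
\[
R(\F,\tilde\eta)\ge\sigma\int_\Sigma\eta\,(Z_\eps\cdot\nu-1)+\int(\chi_{F_i\cap E_j}-\chi_{F_j\cap E_i})\,\mathcal B+o(\eps^2),
\]
where $\mathcal B=\tilde\eta\,(\sigma\dv Z_\eps-\lambda_i+\lambda_j)+(\sigma Z_\eps-\xi)\cdot\nabla\tilde\eta$. By (P2) we have $\sigma\Delta t=\lambda_i-\lambda_j-\sigma|A|^2t+O(t^2)$. With (K4), this gives
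\[
\mathcal B=\eps\sigma\dv(\tilde\eta Z)-\sigma t\,\big(\eta|A|^2+X\cdot\nabla\eta\big)+o(t)+O(\eps^2).
\]
Now \eqref{eq:limits} and \eqref{eq:far} yield
\[
\liminf\frac{R(\F,\tilde\eta)}{\eps^2}\ge\sigma\int_\Sigma\Big(-\tfrac12\eta|Z|^2-\eta\,Z\cdot\nabla f-\tfrac12f^2\big(\eta|A|^2+X\cdot\nabla\eta\big)\Big).
\]
Let $Z\to-\nabla f$ in $L^2(\Sigma)$, and sum over the faces. By \eqref{eq:sum},
\begin{equation}\label{eq:Qeta}
\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\Big(\eta_{ij}\big(|\nabla f_{ij}|^2-|A|^2f_{ij}^2\big)-f_{ij}^2\,X_{ij}\cdot\nabla\eta_{ij}\Big)\le0 .
\end{equation}

\emph{Step 3. Removing the cutoffs.} By approximation, \eqref{eq:Qeta} holds for Lipschitz cutoffs. With $\theta$ as in the previous proof and $\rho,\rho'$ small, take $\eta_{ij}=\theta(r/\rho)\,\theta(\varrho/\rho')$ near $K$. Let first $\rho\to0$. By (K4) and the trace theorem,
\[
-\int_{\Sigma_{ij}}\theta(\varrho/\rho')f_{ij}^2\,X_{ij}\cdot\nabla\big[\theta(r/\rho)\big]\to\int_{\Gamma\cap\overline{\Sigma_{ij}}}\theta(\varrho/\rho')\,q_{ij}f_{ij}^2 .
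\]
Since $|X_{ij}|\lesssim\varrho^{\beta-1}$ by (K1), the term containing $\nabla[\theta(\varrho/\rho')]$ is bounded by $C\int_{\{\varrho\le2\rho'\}}\varrho^{\beta-2}f_{ij}^2$. This tends to $0$ as $\rho'\to0$, by \eqref{eq:hardy}. Dominated convergence in the remaining terms gives $Q(f)\le0$.
\end{proof}

Suppose now that $U=\R^n$ and that $E_1,\dots,E_{N-1}$ are bounded, so that $\E$ is a bubble cluster. Let $\mathcal K$ be the space of variations $f_{ij}=Y\cdot\nu_{ij}$, where $Y$ is an infinitesimal rigid motion.

\begin{cor}\label{cor:cluster}
Assume that $Q(f)>0$ for every volume preserving variation $f\notin\mathcal K$. For every $R>0$ there are $c,\eps_0>0$ such that
\[
P_\F(\R^n)-P_\E(\R^n)\ge c\inf_{\mathsf T\text{ rigid motion}}|\mathsf T\F\triangle\E|^2
\]
whenever $|\F\triangle\E|\le\eps_0$, and $F_a\subset B_R(0)$ and $|F_a|=|E_a|$ for all $a<N$.
\end{cor}

\begin{proof}
Let $Y_1,\dots,Y_m$ induce a basis of $\mathcal K$. The functionals $f\mapsto\sum_{i<j}\int f_{ij}(g_i-g_j)$, with $g\in C_c^\infty(\R^n;\R^N)$, separate points. So we can choose $g^1,\dots,g^m$ inducing the dual basis. For $z\in\R^m$ let $\mathsf T_z$ be the time-one flow of $\sum_lz_lY_l$, and put
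\[
\Psi^l_\F(z)=\sum_a\Big(\int_{F_a}g_a^l\circ\mathsf T_z-\int_{E_a}g_a^l\Big).
\]
Then $\Psi_\E(0)=0$ and $D\Psi_\E(0)=\mathrm{Id}$, and $\Psi_\F\to\Psi_\E$ in $C^1$ near $0$ as $|\F\triangle\E|\to0$. Hence $\Psi_\F$ has a zero $z$ close to $0$. Apply Theorem \ref{thm:stable} to $\mathsf T_z\F$, with $K$ a large ball and with the constraints given by the volumes and by the $g^l$. No nonzero element of $\mathcal K$ satisfies these constraints, so the hypothesis of the theorem holds.
\end{proof}

\begin{rem}\label{rem:sharp}
The exponent $2$ in Theorem \ref{thm:stable} is optimal: a smooth normal displacement of size $t$ of a piece of a face changes $\En$ by $O(t^2)$, while $|\F\triangle\E|\approx|t|$. Closeness in $L^1$ cannot be dropped from Theorems \ref{thm:flat} and \ref{thm:stable}, as shown by the network with two triple junctions in the last remark of \cite{PP}. Theorem \ref{thm:flat} is not a special case of Theorem \ref{thm:stable}, since a hexagonal cell of a planar network can be inflated without changing the length.

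We do not treat curved partitions with degenerate second variation beyond the small balls of Theorem \ref{thm:local}, nor non-simplicial singularities. The latter can occur in minimizers when $n\ge4$ or when the tensions are unequal, but not for equal tensions in $\R^2$ or $\R^3$.
\end{rem}

\end{document}
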